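\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\W}{\mathbb{W}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Oh}{\mathcal{O}_h}
\newcommand{\D}{\mathcal{D}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\fo}{\mathfrak{o}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fv}{\mathfrak{v}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\td}{\mathrm{td}}
\newcommand{\ch}{\mathrm{ch}}
\newcommand{\gh}{\mathrm{gh}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Spec}{\mathrm{Spec}\,}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\title{Quantization of semistable sheaves on singular Lagrangian subvarieties.}
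\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\Oh$ be a deformation quantization of a smooth quasi-projective variety with an exact algebraic symplectic form. We prove that a semistable sheaf with projective Lagrangian support deforms to an $\Oh$-module, provided that its Mukai vector and the period of $\Oh$ satisfy topological conditions. The support may be reducible, non-reduced and arbitrarily singular. Such a sheaf is Cohen--Macaulay, and its whole versal family can be quantized.
\end{abstract}

\section*{Introduction.}

Let $X$ be a smooth quasi-projective complex variety of dimension $2n$ with an algebraic symplectic form $\omega$. Let $\Oh$ be a deformation quantization of $\OO_X$, with period
$$[\omega]+h\omega_1+h^2\omega_2+\ldots\in H^2_{DR}(X)[[h]]$$
in the sense of \cite{BK}, normalized as in \cite{BC}. A \emph{quantization} of a coherent sheaf $F$ is an $h$-adically complete $\Oh$-module, flat over $\C[[h]]$, which reduces to $F$ modulo $h$. The basic problem is to decide when a quantization exists and to describe all of them.

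Baranovsky and Chen \cite{BC} solved it for vector bundles on smooth Lagrangian subvarieties. Their method rests on the fact that all such bundles have one formal local model. A sheaf with singular or non-reduced support has no such model, and one faces an infinite sequence of obstructions in $\Ext^2(F,F)$. We show that for exact $\omega$ and projective support, stability together with a numerical condition removes all of them.

Fix an ample class $H$ and a class $c=c_1(L)/r$, where $L$ is a line bundle on $X$ and $r\geq1$. For a sheaf $F$ with projective support $Y$, let $\tau(F)\in CH_*(Y)_{\mathbb Q}$ be its Riemann--Roch class \cite[Chapter 18]{Fu}. The \emph{Mukai vector} of $F$ and, when $\dim Y=n$, its \emph{slope} are
$$v(F)=e^{-c}\,\td(X)^{-1/2}\cap\tau(F),\qquad
\mu(F)=\frac{\deg(H^{n-1}\cap v(F))}{\deg(H^n\cap v(F))}.$$
We call $F$ \emph{semistable} if it is pure of dimension $n$ and no nonzero subsheaf has larger slope. For $c=0$ this is the usual slope semistability.

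Flat deformations of $F$ to modules over $\Oh\otimes_{\C[[h]]}A$, where $A$ runs over Artin local $\C[[h]]$-algebras, have tangent space $\Ext^1(F,F)$ and obstructions in $\Ext^2(F,F)$. So they have a hull $R_h$. The ring $R_0=R_h/hR_h$ is the base of the usual miniversal deformation of $F$.

\begin{theorem}\label{main}
Assume that $\omega=d\lambda$ for an algebraic $1$-form $\lambda$. Let $F$ be a coherent sheaf with projective support $j:Y\to X$ of dimension $n$, such that:
\begin{enumerate}
\item $j^*\omega_1=j^*c$ and $j^*\omega_k=0$ for $k\geq2$, in $H^2(Y,\C)$;
\item $\deg(a\cap v(F))=0$ for every monomial $a$ of degree less than $n$ in $H$, $c$ and the Chern classes of $X$;
\item $F$ is semistable.
\end{enumerate}
Then $F$ is Cohen--Macaulay and admits a quantization. Moreover, there is an isomorphism of $\C[[h]]$-algebras
$$R_h\simeq R_0[[h]].$$
Thus every formal arc in $\Spec R_0$ gives a quantization of $F$, and every quantization arises in this way.
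\end{theorem}

The support is automatically Lagrangian, since $1$-forms on a projective resolution are closed. Condition 2 holds when $v(F)$ is homologous to the support cycle of $F$. The form $\omega$ is exact whenever a $\C^*$-action rescales it nontrivially. So the theorem applies to sheaves on arbitrary Hitchin fibres in smooth moduli spaces of Higgs bundles, and on the cores of conical symplectic resolutions. For a torsion free sheaf of rank one on an integral $Y$, condition 3 is empty, and the criterion is purely topological.

For cotangent bundles the statement is already deep. Take $X=T^*M$ with $M$ smooth projective, the quantization by differential operators, and $c=-\frac12c_1(K_M)$. The theorem then says that a slope semistable Higgs sheaf with vanishing Chern classes is locally free and deforms to a flat $h$-connection, and that the moduli of $h$-connections are formally locally a product. These are theorems of Simpson \cite{S1,S2}. When the Higgs field vanishes, one gets the existence of a flat connection, which for stable bundles is due to Narasimhan--Seshadri, Donaldson and Uhlenbeck--Yau. Theorem \ref{main} extends this part of nonabelian Hodge theory to all exact symplectic varieties, and its proof uses no metrics.

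Instead we reduce modulo a large prime $p$. There the quantization extends to a family over $\PP^1$ whose fibres at $0$ and at $\infty$ are both categories of coherent sheaves. Under condition 2 the moduli stacks at these two points are isomorphic. We show that the moduli stack is locally constant away from $0$. Counting associated points then leaves no room for an obstruction at $0$.

Section 1 relates quantizations to twisted differential operators on $X$ itself. Section 2 constructs the family over $\PP^1$. Section 3 splits it on projective subschemes away from $0$, and Section 4 applies this to moduli stacks. The count and the proof of Theorem \ref{main} are in Section 5. Section 6 discusses the hypotheses and what remains open.

\bigskip\noindent
Existence theorems for smooth Lagrangians are due to D'Agnolo and Schapira \cite{DS}, to Baranovsky, Ginzburg, Kaledin and Pecharich \cite{BGKP}, and to Baranovsky and Chen \cite{BC}; see \cite{Mu} for positive characteristic. Baranovsky and Ginzburg deduced from the algebraic index theorem a vanishing theorem for the Mukai vector of a quantizable sheaf. See \cite{Ba} for smooth support, and \cite{MSY} for an account and applications with singular support. Theorem \ref{main} is a converse to that result, which we do not use.

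A family of categories over $\PP^1$ with the above two fibres was constructed by Bogdanova, Kubrak, Travkin and Vologodsky \cite{BKTV}, following \cite{BV}. Our explicit algebra is modelled on their picture. Section 3 continues to all orders the splitting of Ogus and Vologodsky \cite{OV}, and Proposition \ref{moduli} is an analogue of results of Groechenig and Chen--Zhu for curves \cite{Gr,CZ}. Combining Cartier descent with semistable reduction is the idea of the Higgs--de Rham flow \cite{LSZ,La2}, which Esnault and Groechenig \cite{EG} combined with a count of rigid objects. Semicontinuity of invariants attached to associated points goes back to Hartshorne \cite{Ha}.

\bigskip\noindent
\textbf{Notation.} We put $h=t^2$ and write $Sp$ for $Sp_{2n}$. In characteristic $p$ a prime denotes the Frobenius twist, $\Fr:X\to X'$ is the relative Frobenius, and $D_X$ is the sheaf of crystalline differential operators.

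\section{Quantizations and differential operators.}

We recall the formal geometry of \cite[Section 3]{BK} and \cite[Sections 1.3, 1.4]{BKTV}. Give the formal disc with coordinates $x^1,\ldots,x^{2n}$ a constant symplectic form $(\omega_{ab})$, with inverse matrix $(\omega^{ab})$. Let $\D=\C[[x,h]]$ carry the Moyal product, $[x^a,x^b]=h\omega^{ab}$. Grade the Lie algebra $\fg=h^{-1}\D/h^{-1}\C$ by $\deg x^a=1$, $\deg h=2$. Its non-negative part is the Lie algebra of a group $G$, the semidirect product of $Sp\times\C^*$ and a pro-unipotent group. There are extensions of Harish Chandra pairs
$$1\to\langle\D^*,\D\rangle\to\langle G,\fg\rangle\to\langle \mathrm{Symp},\mathrm{Ham}\rangle\to1,$$
\begin{equation}\label{central}
1\to\langle\C[[h]]^*,\C[[h]]\rangle\to\langle G,\fg\rangle\to\langle\mathrm{Aut}\,\D,\mathrm{Der}\,\D\rangle\to1.
\end{equation}
Here $\mathrm{Symp}$ and $\mathrm{Ham}$ are the symplectic automorphisms and vector fields of the disc.

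Formal Darboux coordinates on $X$ form a transitive $\langle\mathrm{Symp},\mathrm{Ham}\rangle$-torsor. Its lifts $P$ to $\langle G,\fg\rangle$ exist locally and are locally isomorphic. The flat sections of $P\times_G\D$ form a quantization $\OO_P$, and $\mathrm{Aut}(P)=\OO_P^*$. A \emph{canonical module} assigns to each local lift $P$ an $\OO_P$-module $M_P$, functorially in $P$, so that an automorphism $a\in\OO_P^*$ acts by multiplication by $a$.

The character of $G$ equal to $a\mapsto a(0)^{-1}$ on $\D^*$ gives a line bundle $\LL_P$. The sheaves $\LL_P\otimes M_P/hM_P$ glue to an $\OO_X$-module, which we call the reduction of $M$. These notions are \'etale local, so they make sense on the $\mu_r$-gerbe of $r$-th roots of $L$. Let $R_h^{can}$ be the hull for deformations of $F\otimes L^{-1/r}$ to a canonical module on this gerbe.

\begin{lemma}\label{reduce}
To prove Theorem \ref{main}, it suffices to show that conditions 2 and 3 imply that $F$ is Cohen--Macaulay and that $R^{can}_h\simeq R_0[[h]]$.
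\end{lemma}

\begin{proof}
Since $Y$ is projective, analytification preserves the groups $\Ext^i(F,F)$, and hence the hulls. So we may work on an analytic neighbourhood which retracts onto $Y$.

The lifts along \eqref{central} of the torsor of $\Oh$ form a gerbe under the constant sheaf $\C[[h]]^*$. By the definition of the period, the obstruction to lifting to the universal cover of $G$ is $\omega_1+h\omega_2+\ldots$, and the class of this gerbe is its exponential. By condition 1 this is the class induced by the gerbe of roots of $L$. Hence there is a lift $P$, twisted by that gerbe, with $\OO_P=\Oh$. The constant term of the obstruction to lifting $P$ to the universal cover is measured by the Chern class of $\LL_P$. In the normalization of \cite{BC} this reads $c_1(\LL_P)=-\omega_1$. Thus $\LL_P=N\otimes L^{-1/r}$ for a line bundle $N$ whose rational Chern class vanishes.

So deformations of $F$ over $\Oh$ are canonical deformations of $F\otimes N\otimes L^{-1/r}$. The sheaf $F\otimes N$ is algebraic by GAGA and satisfies conditions 2 and 3. This gives $R_h\simeq R_0[[h]]$. Finally, a homomorphism $R_h\to\C[[h]]$ gives a compatible system of flat deformations modulo powers of $h$, whose limit is a quantization. Every quantization arises in this way by versality.
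\end{proof}

Let $\B$ be the sheaf of algebras generated by $\OO_X[t]$ and symbols $z_v$, left $\OO_X$-linear in the vector field $v$, with relations
\begin{equation}\label{rel}
[z_v,f]=t\,v(f),\qquad [z_v,z_w]=t\,z_{[v,w]}+\omega(v,w).
\end{equation}
It depends only on $\omega$, and it embeds into $D_X[t^{\pm1}]$ by $z_v=tv+t^{-1}\lambda(v)$. Ordered monomials in the $z_v$, for $v$ in a local frame, form a basis over $\OO_X[t]$. A symplectic frame identifies $\B/t\B$ with $\OO_X\otimes W$. Here $W$ is the polynomial Weyl algebra with generators $z_a$ and relations $[z_a,z_b]=\omega_{ab}$.

To compare $\B$ with $\OO_P\otimes W$ we need changes of frame to be inner. Let $\mathcal K$ be the smash product of $\OO_X\otimes W$ with the sheaf of groups $Sp(\OO_X)$. It is an $\OO_X$-algebra with a flat connection, defined by $\nabla g=g\cdot(g^{-1}dg)$, where $\mathfrak{sp}\subset W$ consists of the symmetrized quadratic elements. Locally $\OO_P$ is $\OO_X[[h]]$ with a product given by bidifferential operators. The connection extends this product to $\mathcal K[[t]]$. The resulting algebra contains $\OO_P\widehat\otimes W:=(\OO_X\otimes W)[[t]]$, and this subalgebra is normalized by the group
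$$\U(\OO_P)=\{\,g\cdot u:\ g\in Sp(\OO_X),\ u\in\OO_X^*+t(\OO_X\otimes W)[[t]]\,\}.$$
The same construction on the disc gives a group $\U(\D)$. Taylor expansion identifies $\U(\OO_P)$ with the flat sections of $P\times_G\U(\D)$.

\begin{prop}\label{landau}
There is a right $\U(\OO_P)$-torsor $\T_P$, functorial in $P$, with the following properties.
\begin{enumerate}
\item An automorphism $a\in\OO_P^*$ acts on $\T_P$ by right multiplication by $a^{-1}$.
\item Modulo $t$, a section of $\T_P$ is a symplectic frame of $T_X$ together with a trivialization of $\LL_P$.
\item A section $\sigma$ gives an isomorphism $\iota_\sigma$ from $\OO_P\widehat\otimes W$ to the $t$-adic completion of $\B$. Modulo $t$ it is given by the frame, and $\iota_{\sigma g}=\iota_\sigma\circ\mathrm{Ad}(g)$.
\end{enumerate}
\end{prop}

\begin{proof}
In the completed algebra $\B$ of the disc put $\zeta^a=\omega^{ab}z_b$ and $\tilde x^a=x^a+t\zeta^a$. These are the guiding centre coordinates of the Landau problem. The $\tilde x^a$ commute with the $z_b$, and $[\tilde x^a,\tilde x^b]=h\omega^{ab}$. So this algebra is $\D\widehat\otimes W$, and a function $f(x)$ has Weyl symbol $f(\tilde x-t\zeta)$.

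For $f\in\D$ with reduction $f_0$ modulo $h$, put
$$\rho_1(f/h)=f(\tilde x)/h,\qquad \rho_2(f/h)=f_0(x)/h+t^{-1}\partial_af_0(x)\,\zeta^a .$$
The second expression is the Kostant--Souriau operator. By \eqref{rel}, the commutator with it is the natural action on $\B$ of the Hamiltonian vector field of $f_0$. Both $\rho_i$ are homomorphisms of Lie algebras. Their difference $b=\rho_2-\rho_1$ is defined on $\fg$. By Taylor's formula it has no pole in $t$:
$$b(f/h)=-\tfrac12\partial_a\partial_bf_0(\tilde x)\zeta^a\zeta^b-f_1(\tilde x)+O(t),\qquad f=f_0+hf_1+\ldots$$
So $b$ is a crossed homomorphism from $\fg$ to the Lie algebra of $\U(\D)$. It preserves degrees if $\deg t=1$ and $\deg\zeta=0$. It is the standard inclusion on $\mathfrak{sp}$, and $b(a)=-a$ for $a\in\D$. Hence it integrates to a crossed homomorphism $G\to\U(\D)$, equal to $a\mapsto a^{-1}$ on $\D^*$.

Twist the action of $\langle G,\fg\rangle$ on $\U(\D)$ by left multiplication by this cocycle. Let $\T_P$ be the sheaf of flat sections of the associated bundle. Properties 1 and 2 follow from the formula for $b$. The higher quotients of the $t$-adic filtration are jet bundles of quasi-coherent sheaves, and their de Rham complexes resolve those sheaves. So on an affine open set every section modulo $t$ lifts to $\T_P$, and $\T_P$ is a torsor. By the definition of $b$, conjugation by a section of $\T_P$ is a horizontal isomorphism from the jets of $\OO_P\widehat\otimes W$ to the jets of $\B$. Taking flat sections gives property 3.
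\end{proof}

\section{A family of algebras over the projective line.}

From now on $F$ satisfies conditions 2 and 3. Replace $H$ by a very ample multiple, and remove from $X$ a linear subspace of codimension $n+1$ disjoint from $Y$. Then $X$ is locally closed in the total space $\mathbb T$ of a bundle $\OO(1)^{\oplus q}$ over $\PP^n$.

Choose a finitely generated subring $\fo\subset\C$, smooth over $\mathbb Z$, over which all our data are defined and $F$ is flat. A \emph{closed fibre} means a base change along a homomorphism $\fo\to k=\overline{\mathbb F}_p$ with $p\equiv1\pmod r$. Closed fibres exist for every such $\fo$, by Dirichlet's theorem. We will enlarge $\fo$ several times. In particular we may assume that $p$ is large and, by openness of semistability, that $F$ remains semistable. We keep the letters $X$, $F$ and so on for the objects over $k$.

For a scalar $s$ consider the Azumaya algebra on $X'$
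$$\mathsf A_s=D_X/\big(v^p-v^{[p]}+s\lambda(v)^p\big).$$
It has rank $p^{4n}$, and $\mathsf A_0=\End(\Fr_*\OO_X)$; see \cite[Section 2]{OV}. The identity $(v+f)^p=v^p+f^p+v^{p-1}(f)$ in $D_X$ shows that the central element
$$\psi_v=t^p\big(v^p-v^{[p]}+t^{-2p}\lambda(v)^p\big)$$
lies in $\B$:
\begin{equation}\label{psi}
\psi_v=z_v^p-t^{p-1}z_{v^{[p]}}+t^{p-2}\big(\lambda(v^{[p]})-v^{p-1}(\lambda(v))\big).
\end{equation}
It is $p$-linear in $v$. So $\B/(\psi_v)$ has a local basis over $\OO_X[t]$ formed by the monomials with all exponents less than $p$. For $t\ne0$ this quotient is $\mathsf A_s$ with $s=t^{-2p}$, which also makes sense at $t=\infty$. We obtain a locally free sheaf of algebras $\Lambda$ on $X'\times\PP^1$.

The quotient $W/(z_a^p)$ is a matrix algebra $\End(S)$ with $\dim S=p^n$. The action of the simply connected group $Sp$ on it lifts to a representation on $S$. Its differential is given by $\mathfrak{sp}\subset W$, since $\mathfrak{sp}$ has no characters. Let $\cS_0$ be the bundle on $X$ associated with $S$, and put $\cS=\cS_0\otimes L^{(p-1)/r}$. Then
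$$\Lambda_0=\Fr_*\End(\cS),\qquad \Lambda_\infty=\End(\Fr_*\OO_X).$$
Thus $E\mapsto\Fr_*(E\otimes\cS)$ identifies sheaves on $X$ with $\Lambda_0$-modules, and $E\mapsto E\otimes\Fr_*\OO_X$ identifies sheaves on $X'$ with $\Lambda_\infty$-modules.

\begin{lemma}\label{morita}
Fix $m$. After enlarging $\fo$, canonical modules modulo $h^m$ are defined over $\fo$, and the following holds in each closed fibre. Over Artin local $k[t]/(t^{2m})$-algebras, canonical deformations of $F\otimes L^{-1/r}$ are equivalent to deformations of $\Fr_*(F\otimes\cS)$ as a $\Lambda$-module.
\end{lemma}

\begin{proof}
Choose lifts $P$ and sections $\sigma$ of $\T_P$ on a finite affine covering, and isomorphisms between the lifts on the intersections. Modulo $t^{2m}$, the algebras, the maps $\iota_\sigma$ and all gluing data involve finitely many coefficients. We adjoin these to $\fo$, and work modulo $t^{2m}$ in a closed fibre.

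Write $\iota_\sigma(z_a)=z_v+tb$. We claim that $(z_v+tb)^p=\psi_v$ for large $p$. Filter $\B$ by giving $z$, functions and $t$ the weights $1$, $0$ and $-1$. By \eqref{rel}, a commutator has weight at most the sum of the weights minus $2$. Elements of weight at most $-2m$ vanish. The weight of $tb$ is bounded by some $w\geq1$ independent of $p$. By Jacobson's formula, $(z_v+tb)^p-z_v^p-(tb)^p$ is a combination of Lie words of length $p$ in $z_v$ and $tb$. A nonzero word contains $tb$ fewer than $2m$ times, so its weight is at most $p+2mw-2(p-1)$. Hence all these words vanish for large $p$, and \eqref{psi} gives the claim.

Therefore $\iota_\sigma$ induces an isomorphism $\OO_P\otimes\End(S)\simeq\Lambda$. The natural map $\mathcal K\to\OO_X\otimes\End(S)$ is a horizontal homomorphism of algebras. So $\U(\OO_P)$ acts on $M_P\otimes S$, for every canonical module $M$. By Proposition \ref{landau}, the sheaves $\T_P\times_{\U(\OO_P)}(M_P\otimes S)$ glue to a $\Lambda$-module. This functor is locally a Morita equivalence, hence an equivalence. At $t=0$ it is tensor product with $\cS_0$.

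The construction is local, so it applies on the gerbe of roots of $L$. There tensor product with $(L')^{1/r}$ turns our twisted $\Lambda$-modules into ordinary ones. Since $L^{-1/r}\otimes\Fr^*(L')^{1/r}=L^{(p-1)/r}$, the lemma follows.
\end{proof}

For a module $V$ with projective support over any fibre $\Lambda_t$, put
$$v(V)=\ch(\Fr_*\OO_X)^{-1}e^{-c'}\td(X')^{-1/2}\cap\tau(V).$$
Define slope and semistability as before, using submodules. The \emph{type} of a sheaf or a module is the collection of numbers $\deg(a\cap v)$, for all monomials $a$ in $H$, $c$ and the Chern classes of the tangent bundle.

\begin{lemma}\label{mukai}
We have $v(E\otimes\Fr_*\OO_X)=v(E)$ and $v(\Fr_*(E\otimes\cS))=p^{-n}\Fr_*v(E)$. Hence both equivalences identify semistable sheaves of the type of $F$ with semistable modules of the type of $F$.
\end{lemma}

\begin{proof}
The first formula is immediate. The bundle $\Fr^*\Fr_*\OO_X$ has a filtration whose associated graded is the truncated symmetric algebra of $\Omega^1_X$. The same holds for $\End(\cS_0)$, and the character of $S$ is self-dual. Since $\Fr^*$ multiplies Chern roots by $p$, we get
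$$\ch(\cS_0)^2=\Fr^*\ch(\Fr_*\OO_X)=p^{2n}\,\td(X)/\Fr^*\td(X').$$
Consequently
$$\ch(\cS)\,e^c\,\td(X)^{1/2}=p^{-n}\Fr^*\big(\ch(\Fr_*\OO_X)\,e^{c'}\td(X')^{1/2}\big).$$
The second formula now follows from the projection formula and $\tau\Fr_*=\Fr_*\tau$. It shows that the number attached to a monomial of degree $i$ is multiplied by $p^{i-n}$. This preserves semistability. It also fixes the type of $F$, by condition 2.
\end{proof}

The numbers in the type are rational combinations of Euler characteristics of twists by vector bundles. So they are constant in flat families, and they determine the Hilbert polynomial. The slope of $V$ is the ordinary slope of $V\otimes(\OO^{r-1}\oplus L'^{-1})$, because $c_1(X)$ and $c_1(\Fr_*\OO_X)$ vanish rationally.

\section{Splitting on projective subschemes.}

For a scheme $T$ over $X'\times\A^1_s$, a \emph{splitting} over $T$ is a line bundle on $X\times_{X'}T$ with a $T$-linear flat connection of $p$-curvature $v\mapsto-s\lambda(v)^p$. Its direct image $N$ on $T$ satisfies $\mathsf A_s|_T=\End(N)$. Splittings make sense for any $1$-form on any smooth variety. They can be pulled back, and tensor product adds the parameters $s$.

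Put $U_m=1+s\OO[s]/(s^m)$. We will see that splittings modulo $s^m$, trivialized at $s=0$, exist locally. The obstruction to gluing them is a functorial class $o_m\in H^2(X',U_m)$.

\begin{lemma}\label{snc}
Let $p\geq5$. Let $\tilde X$ be smooth over the Witt ring $\W(k)$, with a relative simple normal crossing divisor $E$. Let $\lambda$ be a $1$-form on $\tilde X$ which is closed on each component of $E$. Then every $o_m$ vanishes on the subscheme $(pE_k)'$.
\end{lemma}

\begin{proof}
Cover the $p$-adic completion by affine charts, indexed by $a$. On each choose \'etale coordinates $x_1,\ldots,x_d$, each a unit or an equation of a component of $E$, whose product $f$ is an equation of $E$. Let $\phi_a$ be the Frobenius lift $x_i\mapsto x_i^p$. For $j\geq1$ the form $\lambda_j=p^{-j}(\phi_a^j)^*\lambda$ is closed modulo $p$, and the Cartier operator sends it to $\lambda_{j-1}$. Put
$$\beta_a=\sum_{j\geq1}s^{p^{j-1}}\lambda_j .$$
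The $p$-curvature of $d+\beta_a$ is the telescoping sum $\sum_j\big(s^{p^j}\lambda_j(v)^p-s^{p^{j-1}}\lambda_{j-1}(v)^p\big)=-s\lambda(v)^p$. These are the local splittings.

\emph{Transition functions.} Let $A$ be the ring of an affine open set in an intersection of charts. Let $\W=\W(A)$, with ghost components $\gh_j$, Teichm\"uller lifts $[\ ]$ and Verschiebung $\mathsf V$. The ideal $\fv=\mathsf V\W$ satisfies $\fv^2\subset p\fv$. There is a ring map $w_a:A\to\W$ with $\gh_jw_a=\phi_a^j$. Taylor's formula extends it to a map
$$A\to\W[[y_1,\ldots,y_d]],\qquad x_i\mapsto[x_i](1+y_i),$$
which can be evaluated at any $y\in\fv^d$. Each coordinate of one chart is locally a unit times a monomial in the coordinates of another. Hence $w_b$ is the value of this map at a point $y_b\in\fv^d$. Moreover, the variables $y$ of two charts are related by power series over $\W$ with constant terms in $\fv$.

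Let $I_{ab}$ be the integral of $\lambda$ along the segment $\tau y_b$, from $\tau=0$ to $\tau=1$, computed term by term. It converges in $\fv$, since $\fv^i\subset p^{i-1}\fv$. Write $I_{ab}=\mathsf V(J_0,J_1,\ldots)$ and put
$$u_{ab}=\exp\Big(\sum_{j\geq1}\gh_j(I_{ab})\,s^{p^{j-1}}/p^j\Big)=\prod_{i\geq0}\mathrm{AH}(J_is^{p^i})\in1+sA[[s]],$$
where $\mathrm{AH}$ is the Artin--Hasse exponential.

Applying $\gh_j$ to the segment gives a path $\gamma_j$ from $\phi_a^j$ to $\phi_b^j$, and
$$d\,\gh_j(I_{ab})=(\phi_b^j)^*\lambda-(\phi_a^j)^*\lambda-\int_0^1\iota_{\partial_\tau}\gamma_j^*d\lambda .$$
The last term is divisible by $p^{j+1}$. Indeed, $\gamma_j^*x_i$ is linear in $\tau$, and its $\tau$-derivative is divisible by $p$. Its coefficients are $j$-th ghost components, so their differentials are divisible by $p^j$. For any function $g$, the coefficient of $\tau^i$ in $\gamma_j^*g$ is divisible by $p^i$, and this absorbs the denominators $i+1$ and $i+2$ produced by integration. It follows that $d\log u_{ab}\equiv\beta_b-\beta_a$ modulo $p$. So $u_{ab}u_{bc}u_{ac}^{-1}$ represents $o_m$, up to sign.

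\emph{The cocycle.} We compute $I=I_{ab}+I_{bc}-I_{ac}$ in the variables $y$ of the chart $a$. By assumption $d\lambda\in f\,\Omega^2(\log E)$. So $d\lambda$ pulls back to $[f]\sum_{l\geq2}\theta_l$, where $\theta_l$ has coefficients in $\W$ and is homogeneous of degree $l$ in $y,dy$. With $\epsilon$ the Euler field, Poincar\'e's formula gives
$$\lambda=d\Phi+[f]\sum_{l\geq2}l^{-1}\iota_\epsilon\theta_l,$$
where $\Phi$ converges on $\fv^d$. The term $d\Phi$ does not contribute to $I$.

On each of the three paths, the coefficient of $\tau^i$ in $y(\tau)$ lies in $p^{\max(i,1)-1}\fv$. Hence $I$ is $[f]$ times a convergent sum of elements of $(li)^{-1}p^{\max(l,i)-1}\fv$, with $l\geq2$ and $i\geq1$. For $p\geq5$ all these lie in $p\fv$. Thus
$$I=p[f]\mathsf V(e)=\mathsf V(p[f^p]e)$$
for some $e\in\W$. In $\W(A/p)$, multiplication by $p$ raises the components to the $p$-th power and shifts them. So all components of $p[f^p]e$ are divisible by $f^{p^2}$, and the cocycle is $1$ modulo $(p,f^{p^2})$. This ideal is the pullback of the ideal of $(pE_k)'$.
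\end{proof}

\begin{prop}\label{split}
Let $B$ be of finite type over $\fo$, and let $Z\subset X\times B$ be a closed subscheme, proper over $B$. After enlarging $\fo$, the following holds in each closed fibre. There is an \'etale covering $T\to B'\times\A^1_s$ and a splitting over $Z'\times_{B'}T$. On each geometric fibre, its bundle $N$ is a deformation of $\Fr_*\OO_X$ through a connected family of vector bundles.
\end{prop}

\begin{proof}
We may assume $B=\Spec A$. We omit the primes on the schemes.

\emph{Reduction to projective schemes over $k$.} Work first in characteristic zero. Let $\mathfrak p$ run over the associated primes of the finite $A$-module $H^2(Z,\OO)$. By the theorem on formal functions, for large $j$ this module embeds into $\bigoplus H^2(Z\otimes A_{\mathfrak p}/\mathfrak p^j,\OO)$. Choose $g\notin\mathfrak p$ such that $A_1=(A/\mathfrak p)[g^{-1}]$ is smooth. Then $A_1$ lifts to a subring of $(A/\mathfrak p^j)[g^{-1}]$, and $Z_{\mathfrak p}=Z\otimes(A/\mathfrak p^j)[g^{-1}]$ is projective over $A_1$. We are free to localize $A_1$ further. In this way we arrange the following, first in characteristic zero and then over $\fo$.
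\begin{itemize}
\item $Z_{\mathfrak p}$ is flat over $A_1$, the groups $H^i(Z_{\mathfrak p},\OO)$ are free, and the Picard scheme exists and is smooth along the unit section. Here we use generic representability \cite[XII, 1.2]{SGA} and smoothness of group schemes in characteristic zero.
\item The image of $Z_{\mathfrak p}$ in $X_{A_1}$ has a log resolution $\nu:\tilde X\to X_{A_1}$, with reduced preimage $E$. There is an effective divisor $\Delta$ supported on $E$ such that $R\nu_*\OO_\Delta=\OO_{Z^+}$ in every fibre, for a subscheme $Z^+$ through which $Z_{\mathfrak p}\to X_{A_1}$ factors.
\end{itemize}
For the second point, take $\Delta$ to be a large multiple of a $\nu$-antiample effective divisor with support $E$. Define $Z^+$ by the ideal $\nu_*\OO(-\Delta)$, and use $R\nu_*\OO=\OO$ and Serre vanishing. The form $\nu^*\lambda$ is closed on the components of $E$, because in characteristic zero they are smooth and projective.

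By generic freeness, the injection $H^2(Z,\OO)\to\bigoplus H^2(Z_{\mathfrak p},\OO)$ persists in closed fibres once $\fo$ is enlarged. We also arrange that $A_1$ is smooth over $\fo$ and that $\Delta\leq pE$. In a closed fibre we obtain an injection
\begin{equation}\label{inj}
H^2(Z,\OO)\hookrightarrow\prod_\alpha H^2(Z_\alpha,\OO),
\end{equation}
where the $Z_\alpha$ are the fibres of the schemes $Z_{\mathfrak p}$ over the $k$-points of the rings $A_1$.

\emph{A formal splitting.} Each of these points lifts to $\W(k)$. By Lemma \ref{snc}, $o_m$ vanishes on the corresponding fibre of $\Delta$. The sheaf $U_m$ is an iterated extension of copies of $\OO$, so it has the same cohomology on $\Delta$ and on $Z^+$. Hence $o_m$ vanishes on $Z_\alpha$.

Consider the exact sequence
$$H^1(U_{m+1})\to H^1(U_m)\xrightarrow{\ \delta\ }H^2(\OO)\to H^2(U_{m+1})\to H^2(U_m).$$
On $Z_\alpha$ we have $\delta=0$, since the Picard scheme is smooth. By \eqref{inj}, $\delta=0$ on $Z$ as well. Induction on $m$ then shows that $H^2(Z,U_m)$ embeds into $\prod H^2(Z_\alpha,U_m)$. So every $o_m$ vanishes on $Z$. Since $\delta=0$, the splittings modulo $s^m$ can be chosen compatibly.

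\emph{All values of $s$.} Grothendieck's existence theorem gives a splitting over $Z\otimes_AA[[s]]$. Apply Artin approximation for henselian pairs \cite[Tag 0AH5]{St}. It gives an \'etale map $T_1\to B\times\A^1$, which is an isomorphism over $s=0$, and a splitting over $Z\times_BT_1$ which is trivial there. Replace $T_1$ by the union of the connected components of its fibres over $B$ which meet $s=0$. This union is open \cite[15.6.5]{EGA}.

Addition of the parameters defines a smooth map $T_1\times_BT_1\to B\times\A^1$. It is surjective, because the sum of two nonempty open subsets of $\A^1$ is $\A^1$. The tensor product of the two splittings is a splitting over its source. The fibres of the source over $B$ are geometrically connected and contain the trivial splitting. Finally, a smooth surjection has sections \'etale locally.
\end{proof}

\section{Moduli of modules.}

Let $\M\to\PP^1$ be the stack of semistable $\Lambda$-modules with projective support and of the type of $F$. Semistability is open, as for sheaves \cite[2.3.1]{HL}, since quotient modules form closed subschemes of Quot schemes. So $\M$ is algebraic.

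Semistable sheaves on $X$ of the type of $F$ form a stack $\mathcal N$ of finite type over $\fo$. Indeed, $\mu$ differs from the ordinary slope by a bounded amount, and pure sheaves with fixed Hilbert polynomial and bounded maximal slope are bounded in mixed characteristic \cite[Theorem 4.4]{La1}. Lemma \ref{mukai} gives
\begin{equation}\label{ends}
\M_0\simeq\mathcal N_k,\qquad\M_\infty\simeq\mathcal N_k'.
\end{equation}
These two stacks are isomorphic, compatibly with the Frobenius of $k$. Let $u=1/t$ be the coordinate on $\PP^1\setminus\{0\}$.

\begin{prop}\label{moduli}
There is a scheme $B$ of finite type over $\fo$ and a morphism $\mathcal N\to B$ with the following property, once $\fo$ is enlarged. In each closed fibre, $\M_\infty\to B'$ extends to a morphism $\M|_{t\neq0}\to B'\times\A^1_u$. \'Etale locally on $B'\times\A^1_u$, the stack $\M|_{t\ne0}$ is isomorphic to $\M_\infty\times\A^1_u$.
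\end{prop}

\begin{proof}
We use a Hitchin map for the projection $\pi:X\subset\mathbb T\to\PP^n$. Let $E$ be a family in $\mathcal N$ over a scheme $T$. Its support is finite over $\PP^n_T$. So $\pi_*E$ is a flat family of torsion free sheaves, of a fixed rank $e$. It is locally free away from a closed set of fibrewise codimension at least two. The fibre coordinates $y_1,\ldots,y_q$ of $\mathbb T$ act on it by commuting twisted endomorphisms. The coefficients of the polynomial
$$\chi(\xi_0,\xi)=\det(\xi_0+\xi_1y_1+\ldots+\xi_qy_q)$$
extend uniquely to sections of the bundles $\OO(i)$, $i\leq e$, on $\PP^n_T$. This defines a map from $\mathcal N$ to an affine space $B_1$.

Define $Z_1\subset\mathbb T\times B_1$ by the identity $\chi(-\sum\xi_iy_i,\xi)=0$ in the variables $\xi$. It is finite over $\PP^n\times B_1$. By the Cayley--Hamilton theorem and torsion freeness, $E$ is a module over $Z_1\times_{B_1}T$. Over a point of $\PP^n_T$, the polynomial $\chi$ is a product of the linear forms given by the points of the support. This is clear where $\pi_*E$ is locally free, and follows elsewhere by specialization. So $Z_1\times_{B_1}T$ equals the support of $E$ as a set.

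Let $\overline X$ be the closure of $X$ in $\mathbb T$. Let $B\subset B_1$ be the open set over which $Z_1$ misses $\overline X\setminus X$, and put $Z=Z_1\cap(X\times B)$. Then $Z$ is proper over $B$, and $\mathcal N$ maps to $B$.

For $t\ne0$ the algebra $\Lambda$ is Azumaya. It splits on the support of a family of modules, \'etale locally over $(\PP^n)'_T$. The corresponding sheaves are unique up to local isomorphism. So the same formula defines $\M|_{t\ne0}\to B'$, and each family is a module over the pullback of $Z'$.

Now apply Proposition \ref{split} with $s=u^{2p}$. Tensor product with $N$ identifies flat families of sheaves on $Z'$ with flat families of $\Lambda$-modules on $Z'$. It preserves $\chi$ and purity. Since $N$ is a deformation of $\Fr_*\OO_X$, it also preserves the types of all subobjects, and hence semistability.
\end{proof}

In particular $\M$ is of finite type. We also need Langton's theorem.

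\begin{lemma}\label{langton}
Let $O$ be a discrete valuation ring dominating $k[t]_{(t)}$, with fraction field $K$. Let $V\in\M(K)$ be a point whose image in $B'$ extends to $\Spec O$. Then $V$ extends to a point of $\M(O)$.
\end{lemma}

\begin{proof}
The scheme $Z'_O$ is projective over $O$, and $V$ extends to an $O$-flat coherent $\Lambda$-module on it. Run Langton's algorithm as in \cite[2.B.1]{HL}, modifying the extension along the maximal destabilizing submodule of its special fibre. The argument there uses only Harder--Narasimhan filtrations and properness of Quot schemes, so it applies to modules. Namely, if the algorithm did not stop, a destabilizing quotient module would lift modulo all powers of the uniformizer, and would destabilize $V$ over an extension of $K$.

We obtain an extension whose special fibre is semistable modulo sheaves of dimension at most $n-2$. Add to it all local sections of $V$ which lie in it at the generic points of the support of the special fibre. The result is contained in its $S_2$-hull, so it is coherent. Its special fibre is pure and is unchanged in codimension one, hence semistable.
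\end{proof}

\section{Counting associated points.}

Fix $l$ such that $V(l)$ is globally generated and has no higher cohomology, for all $V$ in $\M$. The modules $V$ together with a basis of $H^0(V(l))$ form an open subscheme $Q$ of a Quot scheme. It is quasi-projective, and $Q\to\M$ is a torsor under a general linear group. The following is the version of Theorem \ref{main} in characteristic $p$.

\begin{theorem}\label{charp}
After enlarging $\fo$, the following holds in each closed fibre.
\begin{enumerate}
\item The vector field $\partial/\partial t$ lifts to $Q$ near every point of $Q_0$.
\item Every sheaf in $\mathcal N(k)$ is Cohen--Macaulay.
\end{enumerate}
\end{theorem}

For a coherent sheaf $C$ and a point $\xi$, let $\ell_\xi(C)$ be the length of the largest finite length submodule of $C_\xi$. It is nonzero exactly at the associated points. Let $e_d(C)$ be the sum of these lengths over the points whose closure has dimension $d$.

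\begin{lemma}\label{count}
Let $C$ be a coherent sheaf on a scheme of finite type over $k[t]$. Let $e_d^+$ be the sum of $\ell_\xi(C)$ over the points $\xi$ whose closure has dimension $d+1$, dominates $\A^1$ and meets $t=0$. If $e_d^+\geq e_d(C/tC)$ for all $d$, then $C$ has no $t$-torsion.
\end{lemma}

\begin{proof}
Let $J\subset C$ be the $t$-power torsion, and let $\bar C=C/J$. Suppose that $J\ne0$, and put $d=\dim(J/tJ)$. The sequence
$$0\to J/tJ\to C/tC\to\bar C/t\bar C\to0$$
is exact. Let $C_1\subset\bar C$ be the largest subsheaf of dimension at most $d+1$. The associated points of $\bar C/C_1$ are among those of $\bar C$, so this quotient has no $t$-torsion. Hence $C_1/tC_1$ is a subsheaf of $\bar C/t\bar C$, of dimension at most $d$.

Its $d$-dimensional cycle is the intersection of the $(d+1)$-dimensional cycle of $C_1$ with the divisor $t=0$. So the sum of its coefficients is at least $e_d^+$. The preimage of $C_1/tC_1$ in $C/tC$ has dimension $d$, and its cycle contains in addition that of $J/tJ$. Thus $e_d(C/tC)>e_d^+$, a contradiction.
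\end{proof}

\begin{proof}[Proof of Theorem \ref{charp}]
\emph{The obstruction sheaf.} Embed $Q$ as a closed subscheme of an open set $\mathcal E\subset\PP^N\times\PP^1$. Choose a vector bundle $\mathcal P$ on $\mathcal E$ with a surjection onto the ideal of $Q$. This gives a presentation
$$\mathcal P|_Q\to\Omega^1_{\mathcal E/\PP^1}|_Q\to\Omega^1_{Q/\PP^1}\to0 .$$
Let $C$ be the cokernel of the transpose of the first map. Its formation commutes with base change on $\PP^1$. Differentiating the equations of $Q$ with respect to $t$ gives a section $\kappa$ of $C$ over $t\ne\infty$. It vanishes near a point if and only if $\partial/\partial t$ lifts to $Q$ near that point. This can be tested on a smooth covering, so $\kappa$ vanishes over $t\neq0$ by Proposition \ref{moduli}. It therefore suffices to verify the hypothesis of Lemma \ref{count} for $C$.

Over a local ring, a free presentation is the direct sum of the minimal one, an identity map, and a map to zero. So the cokernel of its transpose depends only on the presented module and on the difference of the two ranks. Passing to a smooth covering pulls back $\Omega^1$ and adds a free summand. Hence, for two smooth atlases of one stack with the same relative dimension and the same difference of ranks, the sheaves $C$ become locally isomorphic on the fibre product.

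In particular the associated subvarieties of $C$ are invariant under the general linear group. We may therefore regard its associated points, and their lengths, as attached to the stack $\M$. By \eqref{ends},
\begin{equation}\label{equal}
e_d(C|_{Q_0})=e_d(C|_{Q_\infty})\quad\text{for all }d.
\end{equation}

\emph{The generic fibre.} By Proposition \ref{moduli}, each associated point of $C$ over $t\ne0$ lies over the generic point of $\beta\times\A^1$, for some point $\beta\in B'$. Fix $\beta$, a dimension $d$ and a length $\ell$. Let $\Sigma_\infty$ be the closure, in the fibre of $\M_\infty$ over $\beta$, of the associated points of $C|_{Q_\infty}$ over $\beta$ of dimension $d$ and length $\ell$. Define $\Sigma$ over $\A^1_{k(\beta)}$ in the same way, using the associated points of $C$ of dimension $d+1$ and length $\ell$. Dimensions are those of the closures in $Q$.

By Proposition \ref{moduli}, $\Sigma$ is isomorphic to $\Sigma_\infty\times\A^1$, \'etale locally on $\A^1_{k(\beta)}$. So the geometric irreducible components of the fibres of $\Sigma$ form a finite \'etale covering of $\A^1_{k(\beta)}$.

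The degree of this covering is bounded independently of the closed fibre. To see this, fix an affine smooth atlas of $\mathcal N$ over $\fo$, and a presentation of its $\Omega^1$. The associated points of $C|_{Q_\infty}$ come from those of the structure sheaf, or of the transposed cokernel, on this atlas. After enlarging $\fo$, their closures are components of the fibres of finitely many subschemes defined over $\fo$ \cite[9.8.3]{EGA}. The fibres of these subschemes over $B$ have a bounded number of geometric components \cite[9.7.9]{EGA}.

We may thus assume that the degree is less than $p$. Then the geometric monodromy group has order prime to $p$, so it is trivial. Hence the covering is pulled back from $k(\beta)$, and $\Sigma$ has as many irreducible components as $\Sigma_\infty$. Summing over $\beta$ and $\ell$ gives
\begin{equation}\label{generic}
e_{d+1}(C|_{t\neq0})=e_d(C|_{Q_\infty}).
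\end{equation}

\emph{Specialization.} Let $\xi\in Q$ be one of these associated points. Extend the $t$-adic valuation of $k(\beta)(t)$ to a discrete valuation of $k(\xi)$, with ring $O$. By Lemma \ref{langton}, the module at $\xi$ extends over $O$. A basis of its sections gives an $O$-point of $Q$, whose generic point differs from $\xi$ by a change of basis. The closure of $\xi$ is invariant, so it meets $Q_0$. Together with \eqref{equal} and \eqref{generic}, this gives $e_d^+=e_d(C|_{Q_0})$ and proves part 1.

\emph{Part 2.} Let $j$ be the largest integer such that $\mathcal Ext^j(E,\OO_X)\ne0$ for some $E\in\mathcal N(k)$, and suppose that $j>n$. Let $d\leq2n-j<n$ be the largest dimension of these sheaves. Let $e>0$ be their largest multiplicity in dimension $d$, which exists by boundedness. Choose $E$ which attains it.

View $E'$ as a point of $\M_\infty$. Over a finite extension of $k(t)$, Proposition \ref{moduli} gives a module $V=E'\otimes N$ with constant image in $B'$. By Lemma \ref{langton} it specializes to $V_0=\Fr_*(E_0\otimes\cS)$ with $E_0\in\mathcal N(k)$. Since $K_X$ is trivial, duality for $\Fr$ gives
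$$\mathcal Ext^i(V_0,\OO_{X'})\simeq\Fr_*\big(\mathcal Ext^i(E_0,\OO_X)\otimes\cS^*\big).$$
These sheaves vanish for $i>j$, so $\mathcal Ext^j$ commutes with the specialization. Its multiplicity in dimension $d$ is $p^{2n}e$ for $V$, and at most $p^{n+d}e$ for $V_0$. This contradicts upper semicontinuity.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The sheaf $F$ is Cohen--Macaulay in a closed fibre, hence also over $\C$. By Lemma \ref{reduce} it remains to study $R=R_h^{can}$, with maximal ideal $\fm$. We claim that for every $m\geq2$ there is a $\C$-linear derivation
$$\partial:R/\fm^m\to R/\fm^{m-1},\qquad\partial h=1 .$$

Let $w$ be coordinates on $\Ext^1(F,F)$, and let $(\varepsilon_i)$ be a basis of $\Ext^2(F,F)$. The ring $R/\fm^m$ is the quotient of $\C[h,w]/(h,w)^m$ by elements $f_i\in(h)+(w)^2$. It is characterized by carrying a deformation which induces the identity on $\Ext^1$, and whose obstruction to extending modulo $(h,w)(f_i)$ is $\sum f_i\varepsilon_i$. These data are finite, and after enlarging $\fo$ the Ext groups commute with base change. So $R/\fm^m$ has a free model over $\fo$, whose closed fibres are the truncated hulls of the corresponding problems over $k$.

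The existence of $\partial$ is a system of inhomogeneous linear equations over $\fo$. If it had no solution over $\C$, then after enlarging $\fo$ it would have none in any closed fibre. So it suffices to solve it in a closed fibre in which Lemma \ref{morita} and Theorem \ref{charp} hold.

Let $R_k$ be the hull over $k[h]/(h^m)$ in such a fibre. Let $\widehat\OO$ be the completed local ring of $Q$ at a point over $\Fr_*(F\otimes\cS)$. By Lemma \ref{morita} and versality, $\widehat\OO/(t^{2m})$ is a power series ring over $R_k[t]/(t^2-h)$. Apply a lift of $\partial/\partial t$, and then set the power series variables to zero. We get a derivation
$$R_k\to R_k[t]/(t^2-h,\,t^{2m-1})=R_k\oplus t\,R_k/(h^{m-1})$$
which sends $h$ to $2t$. Half of its second component gives the required solution. This proves the claim.

The solutions for a given $m$ form a nonempty finite dimensional affine space. So their inverse limit is nonempty, and $R$ has a continuous derivation with $\partial h=1$. By Zariski's lemma, the Taylor map
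$$R\to R_0[[h]],\qquad a\mapsto\sum_i(\partial^ia\bmod h)\,h^i/i!$$
is an isomorphism of $\C[[h]]$-algebras.
\end{proof}

\section{Remarks and open questions.}

\begin{itemize}
\item Semistability cannot be omitted. Let $X=T^*\PP^1$, with trivial period and $c=0$. The bundle $\OO\oplus\OO(-2)$ on the zero section satisfies conditions 1 and 2. It is not projectively flat, so by \cite[Theorem 1]{BC} it has no quantization.

\item The form $\lambda$ is needed only on a Zariski neighbourhood of $Y$. Even so, the theorem does not cover general Lagrangians in compact hyperk\"ahler manifolds. We expect it to hold without exactness, but we have not proved this. The central elements $\psi_v$ use a primitive of $\omega$ modulo $p$, and there is none, even locally, when the Cartier operator does not kill $\omega$.

\item Condition 1 asks $j^*\omega_1$ to be rational and to come from $X$. One would like to allow complex classes, presumably with stability defined by their real parts.

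\item The isomorphism $R_h\simeq R_0[[h]]$ involves choices. For cotangent bundles, harmonic metrics single out a quantization of each stable sheaf. It would be interesting to find such preferred quantizations in general, and to decide whether the Ext groups between them are free over $\C[[h]]$.
\end{itemize}

\end{document}
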